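\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amssymb,amsmath,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cs}{C_{\rm sum}}
\newcommand{\Ci}{C_{\rm in}}
\newcommand{\Ch}{C_{\rm hd}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title{The Capacity of the Full-Duplex Two-way Channel Cannot Be Approximated Within Any Factor Below Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every discrete memoryless two-way channel can be operated in half-duplex mode. The resulting sum rate is easy to compute and is at least half of the sum capacity. We prove that no algorithm has a better guarantee. For every $\eta>0$ we convert a Turing machine into a two-way channel with finite alphabets, rational transition probabilities and one-way capacity $L$ in each direction. If the machine halts, an interactive code achieves rate $L$ in both directions at once, which meets Shannon's outer bound. If it does not halt, the sum capacity is at most $(1+\eta)L$. In both cases non-interactive codes have sum rate at most $(1+\eta)L$. It is therefore undecidable whether interaction almost doubles the sum rate of a given channel or is almost useless. Moreover, every computable inner bound and every computable outer bound misses the capacity of some channel by a factor arbitrarily close to two.
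\end{abstract}

\section{Introduction}

In a two-way channel two nodes exchange messages, and each may {\it interact}, that is, choose its next input according to what it has received. Shannon introduced the model in 1961 and gave an inner bound with independent inputs and an outer bound with dependent inputs \cite{Shannon}. Determining the capacity region of the general discrete memoryless two-way channel has been an open problem since then.

Two questions lie behind this problem: how much is gained by full-duplex operation, and how much of that gain needs interaction? They have been answered for many particular models. On the Gaussian two-way channel, full-duplex operation gives two parallel one-way channels and interaction adds nothing \cite{Han}. Cheng and Devroye reached the same conclusion for the degrees of freedom of the $K$-pair-user two-way interference channel \cite{CD}, and identified deterministic networks in which interaction does not enlarge the capacity region \cite{CD2}. One would like a formula, or at least an algorithm, that answers the two questions for an arbitrary channel.

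The answer is known in advance to within a factor of two, because neither direction can exceed its one-way capacity. We show that, already for one pair of users, this elementary estimate is the best that can be computed.

\subsection{Contributions}

1) From a Turing machine and $\eta>0$ we construct a discrete memoryless two-way channel whose half-duplex sum rate is $L$ and whose non-interactive sum capacity is at most $(1+\eta)L$. If the machine halts, its sum capacity is $2L$.

2) We prove a converse, valid for all interactive codes, which shows that the sum capacity is at most $(1+\eta)L$ if the machine does not halt. Together with 1) this is Theorem \ref{thm:main}.

3) We deduce that two is the exact threshold for computable approximation of the sum capacity (Theorem \ref{thm:approx}). In particular, the capacity region has no single-letter or finite-letter characterization that can be evaluated by an algorithm.

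\subsection{Related Work}

Dueck showed that interaction can beat Shannon's inner bound \cite{Dueck}. The inner bound was improved in \cite{Han} and the outer bound in \cite{ZBS,HW}. A multi-letter expression for the capacity region is known \cite{Kramer}, but it comes with no rate of convergence. Conditions under which Shannon's bounds meet, or nearly meet, are given in \cite{Weng1,Weng2,Seo}.

Undecidability is known for channels with memory \cite{EP,Majumdar}, for network coding \cite{Li}, and for entanglement-assisted covert channels \cite{Mestel}. Our channel is memoryless, has two nodes and has no assistance.

We reduce from the undecidability theorem of Bowen, Chapman, Lubotzky and Vidick \cite{AL1,AL2}, which builds on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}. Channels that deliver messages only when the inputs win a nonlocal game were introduced for interference and multiple-access channels in \cite{QS,Leditzky}. Here the channel also supplies the correlations needed to win. They are variants of Popescu--Rohrlich boxes \cite{PR} and of oblivious transfer \cite{EGL}. Other borrowed tools are credited where they appear.

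\subsection{Outline}
Section \ref{sec:model} gives the system model and the undecidable problem that we use. Section \ref{sec:channel} constructs the channel. Section \ref{sec:main} states the main theorem and proves all of it except the converse, which occupies Section \ref{sec:converse}. Section \ref{sec:approx} treats approximation, and Section \ref{sec:conclusion} concludes.

\section{System Model}
\label{sec:model}

\subsection{The two-way channel}
A channel is a transition law $p(y_1,y_2|x_1,x_2)$ on finite alphabets, with rational entries. Node 1 (Alice) and node 2 (Bob) hold independent uniform messages $M_{12}$ and $M_{21}$ of rates $R_{12}$ and $R_{21}$. A node's {\it view} consists of its message and its outputs so far. At each time $t=1,\dots,n$ its input is a function of its view, and at the end it estimates the other message from its view. The capacity region is the closure of the set of rate pairs achievable with vanishing average error probability, and $\Cs$ is its largest sum rate. Logarithms are to base 2.

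Let $C_{12}=\max_{x_2}\max_{p(x_1)}I(X_1;Y_2|X_2=x_2)$, and define $C_{21}$ symmetrically. The half-duplex sum rate is $\Ch=\max(C_{12},C_{21})$. The largest sum rate without interaction is
\[
\Ci=\max_{p(x_1)p(x_2)}\ I(X_1;Y_2|X_2)+I(X_2;Y_1|X_1).
\]
Shannon's outer bound gives $R_{12}\le C_{12}$ and $R_{21}\le C_{21}$ \cite{Shannon}, so
\begin{equation}
\Ch\le\Ci\le\Cs\le2\Ch. \label{eq:trivial}
\end{equation}

\subsection{Permutation tests}
A {\it test} consists of a finite set $S$, a ball $Q$ of radius at least one around the identity $\id$ in the free group on $S$, and a family $\cA$ of subsets of $Q$. An {\it action} $\sigma$ assigns to each element of $S$ a permutation of a finite nonempty set $\cV$. It extends to the free group by $\sigma_{ww'}=\sigma_w\circ\sigma_{w'}$. A point $z\in\cV$ {\it passes} if $\{q\in Q:\sigma_qz=z\}\in\cA$.

\begin{theorem}[Bowen, Chapman, Lubotzky, Vidick \cite{AL1,AL2}]
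\label{thm:AL}
From a Turing machine one can compute a test and a rational $\lambda>0$ with the following properties. If the machine halts, then in some action every point passes. Otherwise, in every action at least a fraction $\lambda$ of the points fail.
\end{theorem}

In \cite{AL1} a subgroup test is a distribution on finitely many challenges. To obtain the form above, let $Q$ contain all words that occur in them, and let $\cA$ consist of the sets that pass every challenge of positive probability.

\section{Construction of the Channel}
\label{sec:channel}

The channel exchanges an $L$-bit string $a$ of Alice and an $L$-bit string $b$ of Bob only if the nodes present a pair of group elements, called a ticket, that matches $(a,b)$. A ticket is easy to make when one of the strings is already known to both nodes. Otherwise it must be obtained by passing through $k$ stages in series. Each stage is free of charge if the test has a perfect action. If the test is far from satisfiable, Bob must learn a small amount of Alice's channel noise at every stage, and over all stages this is more than the channel can carry.

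\subsection{Parameters}
Fix a test and $\eta=20/\kappa$, where $\kappa$ is a positive integer. We choose large integers $T,\Lambda,k,L$ in this order, with $\kappa$ dividing $L$. Each needs only to exceed a threshold that comes from the explicit estimates below, so all can be computed. Unless stated otherwise, constants in $O(\cdot)$ may depend on everything except $L$, $n$ and the code. Put
\[
s=L/\kappa,\qquad g=15\kappa .
\]

{\it Positions and slots.} Let $Q^d$ be the set of products of $d$ elements of $Q$. A {\it position} is an element of $Q^{T+2}$. A {\it slot} is a sequence $\pi=(d,q_1,\dots,q_{T+2})$ with $0\le d\le T+2$ and all $q_l\in Q$. Its position is $w(\pi)=q_d\cdots q_1$. Let $D$ be the number of slots. Every position belongs to at least one slot.

{\it Roles and blocks.} Let $Q_*=Q\cup\{*\}$. A {\it role} is a pair $(i,q)$ with {\it level} $0\le i\le T+1$ and $q\in Q_*$. Number the roles $c=1,\dots,\bar c$. A {\it cell} of role $c$ holds a value $r\in\Z_{2^c}$, whose sign is $(-1)^r$. A {\it block} of level $i$ consists of one cell of each role $(i,q)$, $q\in Q_*$. Its {\it parity} is the product of the signs of its cells.

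{\it Banks and tracks.} Each stage has $g$ {\it banks}, and each bank has
\[
\nu=\big\lfloor s/(g\,|Q^{T+2}|\,\bar c^{\,2})\big\rfloor
\]
parallel {\it tracks}. For stage $j$ put $\ell_{j,c}=\Lambda^cL^{4j}$ and $m_j=\nu D\sum_c\ell_{j,c}$. A vector in $\F_2^{m_j}$ is thus divided into {\it segments}, one of length $\ell_{j,c}$ for each track of a bank, each slot and each role $c$.

\subsection{Three combinatorial components}
Part (a) below is Margulis's construction of graphs of large girth \cite{Margulis}. Part (c) is a random somewhere-condenser in the sense of \cite{BKSSW}.

\begin{lemma}
\label{lem:objects}
For large $L$ and $1\le j\le k$, the following objects exist and can be computed.

(a) A group $G_j$ with $\log|G_j|=O(L^{4j+3})$ and a map $f_j:(\{0,1\}^L)^2\to G_j$. The bipartite graph that joins $(a,x)$ to $(b,y)$ when $x=yf_j(a,b)$ has no 4-cycle. For every $\cY\subset G_j$ with $\log|\cY|\le L^{4j+2}$, its edges with $y\in\cY$ can be oriented with all out-degrees at most 2.

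(b) A map $F_j:(\{0,1\}^s)^2\to\F_2^{m_j}$. Consider the bipartite graph that joins $(a',x)$ to $(b',y)$ when $x=y+F_j(a',b')$. For every $\cY$ with $|\cY|\le2^{m_j-s}$, its edges with $y\in\cY$ can be oriented with all out-degrees at most $2^{0.6s}$.

(c) Maps $h_1,\dots,h_g:\{0,1\}^L\to\{0,1\}^s$. For any $g$ lists, each of at most $2^{0.6s}$ strings, at most $2^s$ strings $a$ have $h_\gamma(a)$ in the $\gamma$th list for at least half of the indices $\gamma$.
\end{lemma}

\begin{IEEEproof}
The properties are decidable, so it suffices to prove existence. If every nonempty subgraph of a graph has a vertex of degree at most $d$, then deleting such vertices one at a time gives an orientation with out-degrees at most $d$.

(a) The matrices $A=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $A^{\top}$ generate a free group, so the matrices $A^lA^{\top}A^{-l}$, $0\le l<2^{2L}$, are free. Use them as the values of $f_j$, and put $d=L^{4j+2}$. Words of length at most $4d$ in these matrices have entries of size $2^{O(Ld)}$. They remain nontrivial in $G_j=SL_2(\Z_{2^{d'}})$ for a suitable $d'=O(Ld)$. A cycle in the graph gives a nontrivial reduced word equal to the identity, so the girth exceeds $4d$. A subgraph of minimum degree 3 therefore has at least $2^{2d-1}$ edges, whereas only $2^{d+2L}$ edges have $y\in\cY$.

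(b) Choose $F_j$ uniformly. For each nontrivial character $\chi$, the matrix $(\chi(F_j(a',b')))$ has independent uniform signs. For an absolute constant $c_0$, its norm exceeds $c_02^{s/2}$ with probability at most $2e^{-2^s}$ \cite[Thm.~4.4.5]{Vershynin}. Since $m_j\le2^s$, some $F_j$ satisfies this norm bound for all $\chi$. The Fourier transform splits the biadjacency matrix of the graph into these matrices and one all-ones matrix. Hence the number of edges between vertex sets $\cS$ and $\cS'\subset\{0,1\}^s\times\cY$ is at most
\[
2^{-m_j}|\cS||\cS'|+c_02^{s/2}\sqrt{|\cS||\cS'|}\le(1+c_02^{s/2})(|\cS|+|\cS'|).
\]
So every such subgraph has a vertex of degree at most $2^{0.6s}$.

(c) Choose the maps uniformly. For fixed lists, each $a$ has the stated property independently, with probability at most $2^{g-0.2sg}\le2^{-2L}$. Thus $2^s$ strings have it with probability at most $2^{-L2^s}$. There are only $2^{O(s2^{0.6s})}$ choices of lists.
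\end{IEEEproof}

A {\it $j$-ticket} for $(a,b)$ is a pair $x,y\in G_j$ with $x=yf_j(a,b)$. The nodes {\it present} it by entering $(a,x)$ and $(b,y)$ respectively. We take $G_0$ to be trivial, so that a $0$-ticket is always available.

\subsection{Types of gates}
One channel use operates all of the following components in parallel, with separate inputs and independent noise. Components 1)--3) are present for every stage $j=1,\dots,k$.

{\it 1) Blocks.} For each track and level, Alice enters a sign. She alone receives a uniformly random block of that level with that parity.

{\it 2) Lock gates.} There is one for each level $i$ and slot $\pi$. It {\it accepts} if its inputs $(a,x)$, $(b,y)$ form a $(j-1)$-ticket. For each track and each role $c$ of level $i$ it issues a {\it lock}, attached to the cell of that track and role drawn in 1). Bob receives a uniformly random table $Y:\Z_{2^c}\to\F_2^{\ell_{j,c}}$. Let $r$ be the value of the cell and $\gamma$ the bank of the track. If the gate accepts, Alice receives $Y(r)$ plus the corresponding segment of $F_j(h_\gamma(a),h_\gamma(b))$. Otherwise she receives $Y(r)$.

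{\it 3) The collector gate.} The nodes enter $(a,x)$ and $(b,y)$, and Bob enters a coloring $\tau:Q^{T+2}\to Q$. For each track:
\begin{itemize}
\item Alice enters a {\it label} $v(w;c)\in\Z_{2^c}$ for every position $w$ and role $c$;
\item for every slot $\pi$ and role $c$, the nodes present a lock, meaning that Bob enters a table $Y'$ and Alice enters a vector.
\end{itemize}
By the choice of $\nu$, all labels together occupy at most $s$ bits. Write $\langle w;i,q\rangle$ for the sign of the label of position $w$ and role $(i,q)$.

The gate accepts if three conditions hold. First, $(x,y)$ is a $(j-1)$-ticket for $(a,b)$. Second, each of Alice's vectors equals the {\it opened entry} $Y'(v(w(\pi);c))$ plus the corresponding segment of $F_j(h_\gamma(a),h_\gamma(b))$. Third, in every track and for every $w\in Q^{T+1}$,
\begin{align}
&\prod_{q\in Q_*}\langle w;1,q\rangle=\langle w;0,\tau(w)\rangle, \label{eq:c1}\\
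&\prod_{q\in Q_*}\langle w;i,q\rangle=\prod_{q\in Q}\langle qw;i-1,q\rangle\qquad(2\le i\le T+1), \label{eq:c2}\\
&\langle qw;i,\id\rangle=\langle w;i,\id\rangle\qquad\text{for all $i$ and all $q\in Q$ with $\tau(qw)=\tau(w)$}, \label{eq:c3}\\
&\{q\in Q:\tau(qw)=\tau(w)\}\in\cA. \label{eq:c4}
\end{align}
Bob receives a uniform $y'\in G_j$. Alice receives $y'f_j(a,b)$ if the gate accepts, and $y'$ otherwise.

{\it 4) The exit gate.} It accepts if its inputs form a $k$-ticket for $(a,b)$. Then Bob receives $a$ and Alice receives $b$. Otherwise both receive the zero string.

Acceptance is not announced to the nodes. Apart from the exit, Bob's outputs are uniform and independent of the past, and the law of Alice's outputs depends only on her own input.

\section{Capacity with and without Interaction}
\label{sec:main}

Only the exit carries information directly. The other gates create correlation, which the nodes can exploit only by feeding their outputs back into the channel. Whether they can do so efficiently depends on the test.

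\begin{theorem}
\label{thm:main}
From a Turing machine and a rational $\eta>0$ one can compute an integer $L$ and a discrete memoryless two-way channel with $C_{12}=C_{21}=L$ and $\Ci\le(1+\eta)L$, such that:
\begin{enumerate}
\item if the machine halts, the capacity region is $[0,L]^2$;
\item if it does not halt, $\Cs\le(1+\eta)L$.
\end{enumerate}
\end{theorem}

\begin{IEEEproof}
Decrease $\eta$ to the form $20/\kappa$ and apply Section \ref{sec:channel} to the test of Theorem \ref{thm:AL}. For any input distribution, $I(X_1;Y_2|X_2)$ and $I(X_2;Y_1|X_1)$ are at most the entropies of the exit outputs. If one node fixes its exit input, the other can complete a ticket for any string. Hence $C_{12}=C_{21}=L$.

\subsubsection{No interaction}
Let the exit inputs $U,V$ be independent, and call a value {\it light} if its probability is below $L^{-2}$. Let $p$ be the probability that the exit accepts and both values are light. Let $U'$ be an independent copy of $U$. By Cauchy--Schwarz, $p^2$ is at most the probability that $U,U',V$ are light and $V$ is adjacent to both $U$ and $U'$. Distinct vertices have at most one common neighbor, so $p^2\le2L^{-2}$.

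Each side has at most $L^2$ values that are not light. Distinguish four cases: rejection, $U$ not light, only $V$ not light, and both light. Conditioning on the case bounds the sum of the two output entropies by $4+(L+2\log L)+2Lp$. This is at most $(1+\eta)L$ for large $L$.

\subsubsection{Achievability}
Let $\sigma$ be an action on $\cV$ in which every point passes. The graph joining $z$ to the points $\sigma_qz\ne z$, $q\in Q$, has degree less than $|Q|$. Greedy coloring gives $\chi:\cV\to Q$ such that $\chi(\sigma_qz)=\chi(z)$ exactly when $\sigma_qz=z$.

Divide time into frames whose channel uses are indexed by $\cV$. A batch consists of message pairs $(a_z,b_z)$, $z\in\cV$. Suppose the nodes hold $(j-1)$-tickets for a batch. In the next $T+2$ frames they use levels $i=0,\dots,T+1$ of stage $j$, one level per frame. At use $z$ of the frame for level $i$, they present to the lock gate $(i,\pi)$ the ticket with index $\sigma_{w(\pi)}^{-1}z$. In each track, let $r(z;i,q)$ be the cells that Alice receives at this use. She chooses their parity to be
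\[
+1\ \ (i=0),\qquad(-1)^{r(z;0,\chi(z))}\ \ (i=1),\qquad\prod_{q\in Q}(-1)^{r(\sigma_qz;\,i-1,q)}\ \ (i\ge2).
\]
These signs depend only on the preceding frame.

In the following frame, at use $z$, the nodes present to the collector the ticket for $(a_z,b_z)$ and all locks issued for it. They set $v(w;i,q)=r(\sigma_wz;i,q)$ and $\tau(w)=\chi(\sigma_wz)$. The lock of slot $\pi$ is attached to a cell of the point $\sigma_{w(\pi)}z$, so it opens correctly. Conditions \eqref{eq:c1} and \eqref{eq:c2} hold by the choice of parities. Conditions \eqref{eq:c3} and \eqref{eq:c4} hold by the choice of $\chi$ and because $\sigma_wz$ passes. The nodes therefore obtain $j$-tickets.

After stage $k$, one frame at the exit exchanges the batch. A new batch can start in every frame, because different batches then occupy different gates. The delay is fixed, so $(L,L)$ is achievable.

\subsubsection{Converse}
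Statement 2) is proved in the next section.
\end{IEEEproof}

\section{Converse for Interactive Codes}
\label{sec:converse}

Suppose that a rate pair with $R_{12}+R_{21}\ge(1+\eta)L$ is achievable, and take a code of large length $n$. We construct an action in which less than a fraction $\lambda$ of the points fail, so that the machine halts.

We first choose a stage about whose blocks Bob learns almost nothing. A genie argument shows that the collector of this stage must often be given locks of almost full entropy. Such locks can only be obtained by reusing issued locks, so each label points to a definite cell. The pattern of these pointers yields the action.

Throughout, $\eps$ denotes a quantity, not the same at each occurrence, that can be made arbitrarily small by taking $\Lambda$, then $k$, then $L$ large, with the test, $\kappa$ and $T$ fixed. Put $N=ng\nu$. In the whole transmission, each stage draws $N$ blocks of each level.

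\subsection{Choice of a stage}
Order all blocks by time, breaking ties in a fixed way. Bob's final view consists of his exit outputs, which have entropy at most $nL$, and a remainder $\Xi$. Given $\Xi$, the earlier blocks and its own parity, each block is uniform on its parity class. Now condition on the exit outputs as well. By the chain rule, the expected divergences of the blocks from these uniform laws sum to at most $nL$. Fix a stage $j$ whose blocks contribute at most $nL/k$. From now on, blocks and cells are those of stage $j$. Removing the other blocks from the conditioning does not increase the expected divergences.

Below we define a sequence $\gamma^n\in\{0,\dots,g\}^n$. Let $B$ be Bob's final view together with $\gamma^n$. Conditioning on $\gamma^n$ adds at most $n\log(g+1)$ to the sum of divergences. For a block, consider the total variation distance between its law given $B$, the earlier blocks and its parity, and the uniform law on the parity class. The {\it defect} of the block is the expectation of this distance given $B$. Since $\nu$ grows linearly in $L$, at a rate independent of $\Lambda$ and $k$, Pinsker's inequality and Cauchy--Schwarz give
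\begin{equation}
\E\sum_{\text{blocks}}\text{defect}\le\sqrt{(T+2)N\big(nL/k+n\log(g+1)\big)}\le\eps\Lambda^{-\bar c}N. \label{eq:defect}
\end{equation}
Note that under the uniform law on a parity class, the cells in any proper subset of a block are independent and uniform.

\subsection{The collector must receive locks of high entropy}
Call the collector of stage $j$, all gates of later stages, and the exit {\it late}. We recursively define side information $Z_t=(\Gamma_t,O_t,E_t,\Omega_t)$, which a genie gives to both nodes. The code itself is unchanged. A value of a random variable at time $t$ is {\it $d$-likely} if its conditional probability given $Z^{t-1}$ is at least $2^{-d}$. At most $2^d$ values are $d$-likely.

{\it Definition of $O_t$.} Let $y_\gamma\in\F_2^{m_j}$ be the vector of opened entries in bank $\gamma$ at the collector of stage $j$. Call $t$ {\it fresh} if this collector accepts and some $y_\gamma$ is not $(m_j-s)$-likely. In that case let $\gamma_t$ be the first such bank and $O_t=(\gamma_t,y_{\gamma_t})$. Otherwise $\gamma_t=0$ and $O_t$ is empty. Let $\cT$ be the set of fresh times.

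{\it Definition of $E_t$.} Call $t$ {\it exceptional} if some other late gate accepts a ticket whose element $y$ is not $L^{4j+2}$-likely. Then $E_t$ consists of the first such gate and its $y$. Otherwise $E_t$ is empty.

{\it Definition of $\Gamma_t$.} This message states which late gates accept, Alice's labels at the collector of stage $j$, the index $\gamma_t$, and the gate named in $E_t$, if any. For each accepting late gate it also names an {\it informed} node and enables that node to compute both $a$ and $b$, as follows.
\begin{itemize}
\item At a fresh time it contains $(a,b)$ for the collector of stage $j$. At an exceptional time it contains $(a,b)$ for all other late gates. Alice is named in these cases.
\item If $t$ is not exceptional, apply Lemma \ref{lem:objects}(a) to the likely values at each of the other late gates. The presented edge is directed out of one node's input, and one bit identifies the edge to that node.
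\item If $t$ is not fresh, apply Lemma \ref{lem:objects}(b) to the likely values in each bank of the collector. Bob knows $y_\gamma$ from the labels. For one of the nodes, at least half of the $g$ edges are directed out of its vertices. By Lemma \ref{lem:objects}(c), $s$ bits identify the other node's string to it.
\end{itemize}
Consequently
\begin{equation}
H(\Gamma_t)\le2s+2L\Pr(t\text{ fresh})+O(L)\Pr(t\text{ exceptional})+O(1). \label{eq:genie}
\end{equation}
Each node can compute $O_t$ and $E_t$ from its input and $\Gamma_t$.

{\it Definition of $\Omega_t$.} Take Bob's outputs at time $t$ from all late gates except the exit. At each accepting gate where Bob is informed, modify them as follows. Replace the group element $y'$ of a collector by Alice's output. In each table, add to every entry the segment that was added to Alice's output. The result is $\Omega_t$. It is uniform and independent of the past, which includes $\Gamma_t,O_t,E_t$. From $\Omega_t$, $\Gamma_t$, $Z^{t-1}$ and its input, and for Alice also her new blocks, each node can compute its own outputs from these gates.

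We now apply Fano's inequality with $Z^n$ as side information. Given a node's previous view, $Z^{t-1}$ and $\Gamma_t$, everything else it obtains at time $t$, except the exit output, is independent of the other message. The exit output is already known to at least one node. Hence
\begin{equation}
n(R_{12}+R_{21})\le nL+2\sum_tH(\Gamma_t)+o(n). \label{eq:fano}
\end{equation}

For $1\le c\le\bar c+1$, let $J_c$ consist of both messages, $\Gamma^n$, the strings $(a,b)$ and acceptance indicators of all gates, the blocks of all stages, Bob's outputs from stages before $j$, and his stage-$j$ tables of roles less than $c$. Counting bits gives
\begin{equation}
H(J_c)\le O(nL^{4j-1})+ND\sum_{c'<c}2^{c'}\ell_{j,c'}. \label{eq:J}
\end{equation}
The pair $(J_{\bar c+1},\Omega^n)$ determines the whole transmission. Moreover $(\Omega_t,\dots,\Omega_n)$ is independent of $(Z^{t-1},O_t,E_t)$. Therefore
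\[
L^{4j+2}\sum_t\Pr(t\text{ exceptional})\le\sum_tH(E_t|Z^{t-1})\le H(E^n|\Omega^n)\le H(J_{\bar c+1})=O(nL^{4j+1}).
\]
So exceptional times contribute $O(n)$ to the sum of \eqref{eq:genie}. Since $4s=\eta L/5$, inequality \eqref{eq:fano} gives, for large $L$ and $n$,
\begin{equation}
\E|\cT|\ge\eta n/6. \label{eq:many}
\end{equation}
The same chain of inequalities, applied to $O_t$, gives
\begin{equation}
H(O^n|\Omega^n)\ge(m_j-s)\,\E|\cT|. \label{eq:full}
\end{equation}

\subsection{Each label points to a cell}
We use two lemmas. The first is a pointwise form of the chain-rule proof of Shearer-type inequalities \cite{MT}. The second is a version of the Friedgut--Kalai--Naor theorem \cite{FKN}.

\begin{lemma}
\label{lem:weights}
Let $Y=(Y_e)_{e\in\cE}$ be independent uniform bit strings of lengths $|e|$, independent of $\Theta$, and let $Y'$ be any finite random variable. There are weights $0\le\omega_e\le|e|$, which are functions of $(Y,Y',\Theta)$, such that
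\[
\E\sum_e\omega_e\le H(Y'|\Theta)+2|\cE|
\]
and the following holds on every extension of the probability space. If $\cK\subset\cE$ is a function of $J$, and $V$ is both a function of $(Y',J)$ and a function of $(Y_\cK,\Theta,J)$, then
\[
H(V|\Theta)\le\E\sum_{e\in\cK}\omega_e+2H(J).
\]
\end{lemma}

\begin{IEEEproof}
Order $\cE$. Put $\iota_e=|e|+\log P(Y_e|Y_{<e},Y',\Theta)$ and $\omega_e=\max(\iota_e,0)$. We have $\E\sum_e\iota_e=I(Y;Y'|\Theta)$ and $\Pr(\iota_e\le-u)\le2^{-u}$ for $u\ge0$. This proves the first bound.

Given $(Y',\Theta,J)$, predict $Y$ sequentially. Use $P(Y_e|Y_{<e},Y',\Theta)$ for $e\notin\cK$, and use the true conditional law of $Y_\cK$ on $\cK$. The expected logarithmic loss is at least $H(Y|Y',\Theta,J)\ge H(Y|Y',\Theta)-H(J)$. Cancelling the terms with $e\notin\cK$ gives
\[
H(Y_\cK|Y',\Theta,J)\ge\E\sum_{e\in\cK}(|e|-\iota_e)-H(J).
\]
The left side is at most $H(Y_\cK|V,\Theta,J)\le\E\sum_{e\in\cK}|e|-H(V|\Theta,J)$. Finally, $H(V|\Theta)\le H(V|\Theta,J)+H(J)$.
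\end{IEEEproof}

\begin{lemma}
\label{lem:fkn}
Let the variables $r_z$ be independent and uniform on a set of even size $\rho$, and let $f_z=f_z(r_z)$ have mean zero. Let $\phi$ be a $\pm1$-valued random variable with $\|\phi-\sum_zf_z\|_2\le\xi$. Then $\Pr(\phi\ne\psi(r_z))=O(\xi)$ for some $z$ and some $\pm1$-valued function $\psi$ of mean zero. The constant depends only on $\rho$.
\end{lemma}

\begin{IEEEproof}
We may assume that $\xi$ is small. Let $f=\sum_zf_z$, $u_z=\E f_z^2$, $u=\sum_zu_z=1+O(\xi)$ and $U=\sum_{z\ne z'}f_zf_{z'}$. Since $\phi^2=1$ and $\E U=0$,
\[
2\Big(u^2-\sum_zu_z^2\Big)=\E[Uf^2]=\E[U(f-\phi)(f+\phi)]\le\xi\,\|U(f+\phi)\|_2.
\]
We have $f_z^2\le\rho u_z$, so $|U|\le f^2+\rho u$, and Hoeffding's inequality bounds the last norm by a constant. Hence some $u_z\ge u-O(\xi)$, and $\|\phi-f_z\|_2^2=O(\xi)$. Let $\psi$ be the sign of $f_z$. Its mean is $O(\xi)$ and is a multiple of $2/\rho$, so it is zero.
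\end{IEEEproof}

Fix a role $c$, and write $\rho=2^c$ and $\ell=\ell_{j,c}$. Let $\cP$ be the set of locks of role $c$ presented to the collector of stage $j$ at fresh times $t$ in bank $\gamma_t$. It is a function of $B$, and $|\cP|\le ND$. Let $v_p$ be the label of $p\in\cP$, and let $r_z$ be the value of cell $z$.

\begin{lemma}
\label{lem:pointers}
As a function of $B$, one can assign to each $p\in\cP$ a cell $z(p)$ of role $c$ and a $\pm1$-valued function $\psi_p$ of mean zero, such that
\begin{equation}
\E\sum_{p\in\cP}\Pr\big((-1)^{v_p}\ne\psi_p(r_{z(p)})\,\big|\,B\big)\le\eps N. \label{eq:dict}
\end{equation}
Locks that share a label have the same assignment. The expected number of locks assigned to {\it overloaded} cells, those with more than $4D$ assigned locks, is at most $\eps N$.
\end{lemma}

\begin{IEEEproof}
Let $Y=(Y_e)_{e\in\cE}$ be the entries of all tables issued in stage $j$ with role at least $c$. Let $\cE_>$ index those of role greater than $c$. Let $\cK\subset\cE$ contain, from each table, the entry selected by its cell. Let $\Theta$ be Bob's outputs from the late gates other than the exit. Then $Y$ is independent of $\Theta$, and Alice's view is a function of $(Y_\cK,\Theta,J_c)$. By \eqref{eq:J}, $H(J_c)\le\eps N\ell$. We may add any $O(N)$ bits to $J_c$ without affecting this bound.

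Let $Y'$ consist of $\cP$ and Bob's tables at these locks. Take the weights of Lemma \ref{lem:weights}, divide them by $\ell$, and write $\omega(\cdot)$ for the total weight of a set. The weights are functions of $B$. Each is at most $\Lambda^{\bar c}$, and those of role $c$ are at most 1.

{\it Step 1: the presented tables have full entropy.} Let $V$ be the opened entries of $\cP$. In \eqref{eq:full}, the other roles contribute at most their length, and $\gamma^n$ contributes $O(n)$. Also $\Theta$ is a function of $(\Omega^n,J_c)$. Hence $H(V|\Theta)\ge\ell(\E|\cP|-\eps N)$.

The collector accepts at fresh times, so $V$ is determined by Alice's view and $J_c$, and Lemma \ref{lem:weights} applies. Given $B$, an entry of role $c'$ lies in $\cK$ with probability at most $2^{-c'}$ plus the defect of its block. With \eqref{eq:defect} we obtain
\begin{align*}
\E|\cP|-\eps N&\le\E\,\omega(\cK)\le\frac{\E\,\omega(\cE)}{\rho}-\frac{\E\,\omega(\cE_>)}{2\rho}+\eps N,\\
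\E\,\omega(\cE)&\le H(Y'|\Theta)/\ell+\eps N\le\rho\,\E|\cP|+\eps N.
\end{align*}
It follows that
\begin{equation}
\E\,\omega(\cE_>)\le\eps N,\qquad\E\,\omega(\cK)\le\E|\cP|+\eps N,\qquad H(Y'|\Theta)\ge\ell(\rho\,\E|\cP|-\eps N). \label{eq:tight}
\end{equation}
Any random set $\cS$ of entries of $Y'$ can be specified with $O(N)$ bits, and the entries outside it contribute at most their length. So
\begin{equation}
H(Y'_\cS|\Theta)\ge\ell(\E|\cS|-\eps N). \label{eq:subset}
\end{equation}

{\it Step 2: the labels are almost uniform.} Let $\cS$ be the set of entries $(p,\alpha)$ with $\Pr(v_p=\alpha|B)>1/\rho$. Apply Lemma \ref{lem:weights} afresh to $(\cS,Y'_\cS)$, with $V$ the opened entries in $\cS$. The new weights, divided by $\ell$, have expected total at most $\E|\cS|+\eps N$. By \eqref{eq:subset} and \eqref{eq:defect}, the expected number of opened entries in $\cS$ is at most $\E|\cS|/\rho+\eps N$. Equivalently, if $\delta_p$ is the total variation distance from uniform of the law of $v_p$ given $B$, then
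\begin{equation}
\E\sum_p\delta_p\le\eps N. \label{eq:balanced}
\end{equation}

{\it Step 3: changing few cells changes few labels.} Given $B$, couple the cells of role $c$ one after another, each maximally, to uniform variables \cite{Marton}. This gives a uniform vector $r^*$, independent of $B$. By \eqref{eq:defect}, it differs from $r$ in at most $\eps N$ cells on average.

Let $\cX$ be a set of cells of role $c$ determined by $B$, and let $0<u\le1$. Obtain $\tilde r^*$ from $r^*$ by resampling each cell of $\cX$ independently with probability $u$. Draw two transmissions independently, from the conditional laws given $(B,r^*)$ and $(B,\tilde r^*)$. Both have the original law, and they share $B$. Tildes refer to the second one.

Apply Lemma \ref{lem:weights}, with the weights of Step 1, to the entries opened in either transmission. Use the set $\cK\cup\tilde\cK$ and the side information $(J_c,\tilde J_c)$. By \eqref{eq:subset},
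\[
\E|\cP|+\E\#\{p:v_p\ne\tilde v_p\}\le\E\,\omega(\cK\cup\tilde\cK)+\eps N.
\]
Let $\omega(z)\le\rho D$ be the total weight of the $D$ tables attached to cell $z$. Use \eqref{eq:tight}, and replace $r,\tilde r$ by $r^*,\tilde r^*$ at a cost of $\eps N$. An entry attached to a cell of $\cX$ is then selected only in the second transmission with probability $u(1-1/\rho)/\rho$. Thus
\begin{equation}
\E\#\{p:v_p\ne\tilde v_p\}\le u\Big(1-\frac1\rho\Big)\E\sum_{z\in\cX}\frac{\omega(z)}{\rho}+\eps N. \label{eq:lip}
\end{equation}

{\it Step 4: the assignment.} Take all cells and $u=1/2$. The right side of \eqref{eq:lip} is at most $\frac12(1-1/\rho)\E|\cP|+\eps N$.

Fix $B$ and $p$. Expand the functions $\Pr(v_p=\alpha|B,r^*)$ in the Fourier basis of $\Z_\rho^N$. Let $A_d$ be the squared mass, summed over $\alpha$, on characters that involve exactly $d$ cells. Then $\sum_dA_d\le1$ and $A_0\le1/\rho+\delta_p$. Put $\xi_p=1-A_0-A_1$. We have
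\[
\Pr(v_p\ne\tilde v_p|B)=1-\sum_d2^{-d}A_d\ge\frac{1-A_0}{2}+\frac{\xi_p}{4}.
\]
With \eqref{eq:balanced}, this gives $\E\sum_p\xi_p\le\eps N$.

The number $\xi_p$ is the total squared error in approximating the indicators of the events $v_p=\alpha$ by their parts of degree at most one in $r^*$. So $(-1)^{v_p}$ is within $O(\sqrt{\xi_p}+\delta_p)$ in $L^2$ of a sum of mean-zero functions of single cells, with a constant depending only on $\rho$. Apply Lemma \ref{lem:fkn} to each label, sum using Cauchy--Schwarz, and return from $r^*$ to $r$. This proves \eqref{eq:dict}.

{\it Step 5: the loads.} Let $\cX$ be the set of overloaded cells, let $n_\cX\ge4D|\cX|$ be the number of locks assigned to them, and take $u=1$. For each such lock, $\psi_p(r^*_{z(p)})\ne\psi_p(\tilde r^*_{z(p)})$ with probability $1/2$. By Step 4 and \eqref{eq:lip},
\[
\tfrac12\E n_\cX\le D\,\E|\cX|+\eps N\le\tfrac14\E n_\cX+\eps N .
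\]
Hence $\E n_\cX\le\eps N$.
\end{IEEEproof}

\subsection{From cells to blocks}
By \eqref{eq:many}, $|\cT|\ge\eta n/12$ with probability at least $\eta/12$. By Markov's inequality we can fix a value of $B$ for which this holds, and for which the sum of defects and the two quantities in Lemma \ref{lem:pointers}, for all roles, are at most $\eps N$. In this subsection all probabilities are conditional on this value.

An {\it instance} is a fresh time $t$ together with a track of bank $\gamma_t$. Discard an instance if one of its locks has error above $\sqrt\eps$ in \eqref{eq:dict}, is assigned to an overloaded cell, or is assigned to a cell in a block of defect above $\sqrt\eps$. The number discarded is at most $\sqrt\eps N$ times a constant depending only on the test and $T$. So at least $\eta N/(24g)$ instances remain.

In a remaining instance, replace each sign $\langle w;i,q\rangle$ by its assigned function of its assigned cell. Then each of \eqref{eq:c1}--\eqref{eq:c3} holds with probability $1-\eps$. We draw three conclusions.

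{\it 1) For $w\in Q^{T+1}$ and $i\ge1$, the cells assigned to $(w;i,q)$, $q\in Q_*$, form one block $\beta_i(w)$.}

The cells in the relevant equation, \eqref{eq:c1} or \eqref{eq:c2}, have different roles and so are distinct. Consider the latest block that contains any of them. Suppose the equation involves only a proper subset of this block. These cells are within $\eps$ of being uniform and independent of all earlier blocks. The product of the two sides then has mean at most $\eps$, a contradiction. So the equation involves the whole block. The right side has no role of the form $(\cdot,*)$, so this block is the left side.

Given the earlier blocks and the parity of $\beta_i(w)$, the right side is fixed and $\beta_i(w)$ is almost uniform on its parity class. Take $\eps$ small compared with the reciprocal of the size of this class. Then the left side must be constant on at least one parity class. Changing a cell to another value of the same sign preserves the class, so each factor depends only on the sign of its cell. Each factor has mean zero, so the left side equals the parity of $\beta_i(w)$ up to a fixed sign.

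{\it 2) The block $\beta_i(w)$ determines the cells on the right side of its equation.}

Suppose the same block occurs twice, at any positions of any remaining instances. The two right sides then agree up to a fixed sign with probability $1-\eps$. Their cells include no complete block, so they are jointly within $\eps$ of independent uniform variables. If some cell occurred in only one right side, the product of the two would have mean within $\eps$ of zero. So the cells coincide.

For $i=1$, the role of that cell shows that $\beta_1(w)$ determines $\tau(w)$. The higher levels give functions $\varphi_{i,q}$, common to all remaining instances, such that
\begin{equation}
\beta_i(qw)=\varphi_{i,q}(\beta_{i+1}(w))\qquad(1\le i\le T,\ q\in Q,\ w\in Q^T). \label{eq:child}
\end{equation}
Taking $q=\id$ repeatedly, and noting that this case is valid for all $w\in Q^{T+1}$, we see that every $\beta_i(w)$ determines $\tau(w)$.

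{\it 3) The blocks satisfy the test.}

Let $w\in Q^T$ and $q\in Q$. If $\tau(qw)\ne\tau(w)$, then $\beta_i(qw)\ne\beta_i(w)$ by 2). If $\tau(qw)=\tau(w)$, the two cells in \eqref{eq:c3} must coincide, by the independence argument of 2), so $\beta_i(qw)=\beta_i(w)$. By \eqref{eq:c4},
\begin{equation}
\{q\in Q:\beta_i(qw)=\beta_i(w)\}\in\cA\qquad(i\ge1,\ w\in Q^T). \label{eq:pass}
\end{equation}

\subsection{From blocks to permutations}
The remaining instances may be a small fraction of all times and tracks, yet we need an action in which almost every point passes. We use an entropy version of the Morse--Hedlund argument \cite{MH}, applied along a random walk as in \cite{KV}. In this subsection, constants in $O(\cdot)$ depend only on $Q$.

Choose a remaining instance uniformly. Independently, let $W_d$ be a product of $d$ independent uniform elements of $Q$. Put
\[
H_{i,d}=H(\beta_i(W_d))\qquad(1\le i\le T+1,\ 0\le d\le T).
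\]
The position of a uniform slot is distributed as $W_d$ with $d$ uniform among $T+3$ values. No cell in use is overloaded, so each value of $\beta_1(W_d)$ has probability at most $4(T+3)\cdot24g/(\eta N)$. By \eqref{eq:child}, $H_{i,d}$ is nondecreasing in $i$. There are $N$ blocks of each level. Therefore
\[
\log N-\Delta\le H_{i,d}\le\log N,\qquad\Delta=\log\big(96g(T+3)/\eta\big).
\]

For $i\le T$ and $d<T$, define
\[
\alpha=H_{i+1,d+1}-H_{i,d+1},\qquad\alpha'=H_{i+1,d+1}-H_{i,d}.
\]
Let $X_q=\beta_i(qW_d)$ for $q\in Q$, and let $U$ be uniform on $Q$ and independent of everything else. Then $H(\beta_{i+1}(UW_d)|X_U)=\alpha$. By \eqref{eq:child}, $X_\id$ is a function of $U$ and $\beta_{i+1}(UW_d)$. Hence $H(X_U|U)\ge H_{i,d}-\alpha$, and
\[
0\le I(U;X_U)\le\alpha'.
\]
Sum over the $T^2$ pairs $(i,d)$. The terms $\alpha$ telescope to at most $T\Delta$. The terms $\alpha'$ telescope along diagonals to at most $2T\Delta$. Fix a pair with $\alpha+\alpha'\le\zeta^2$, where $\zeta=\sqrt{3\Delta/T}$. We may assume $\zeta\le1$.

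Let $\mu$ be the law of $X_\id$. By Pinsker's inequality, the law of every $X_q$ is within $O(\zeta)$ of $\mu$. The best guess of $\beta_{i+1}(UW_d)$ from $X_U$ errs with probability at most $\alpha$. For a letter $\theta\in S\cup S^{-1}$, let $\Phi_\theta$ be this guess followed by $\varphi_{i,\theta}$. Then, with probability $1-O(\zeta)$,
\begin{equation}
X_{\theta q}=\Phi_\theta(X_q)\qquad\text{whenever }q,\theta q\in Q. \label{eq:walk}
\end{equation}

Let $n_0$ be a common denominator of the values of $\mu$, and let $\cV=\{(z,l):1\le l\le n_0\mu(z)\}$. Call $(z,l)\in\cV$ {\it $\theta$-regular} if $\Phi_{\theta^{-1}}\Phi_\theta z=z$ and $(\Phi_\theta z,l)\in\cV$. By \eqref{eq:walk}, the first condition fails on a fraction $O(\zeta)$ of $\cV$. Where it holds, $\Phi_\theta$ is injective. So the fraction on which only the second fails is at most the $\ell^1$ distance between $\mu$ and the law of $\Phi_\theta(X_\id)$, which is also $O(\zeta)$.

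The map $(z,l)\mapsto(\Phi_\theta z,l)$ is a bijection from the $\theta$-regular points to the $\theta^{-1}$-regular points, and its inverse is the corresponding map for $\theta^{-1}$. Extend these maps to mutually inverse permutations $\sigma_\theta,\sigma_{\theta^{-1}}$ of $\cV$. This defines an action.

Realize a uniform point of $\cV$ as $(X_\id,l)$. Each of its images under the action is again uniform. So with probability $1-O(\zeta)$, every step along every word of $Q$ is regular and \eqref{eq:walk} holds. Then $\sigma_q(X_\id,l)=(X_q,l)$ for all $q\in Q$, and the point passes by \eqref{eq:pass}.

The failing fraction is thus $O(\sqrt{\Delta/T})$. This bound depends only on the test, $\eta$ and $T$, and it tends to zero as $T$ grows. We choose $T$ at the outset to make it less than $\lambda$. By Theorem \ref{thm:AL} the machine halts, which completes the proof of Theorem \ref{thm:main}.

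\section{Approximating the Sum Capacity}
\label{sec:approx}

Call a real-valued function of the channel {\it computable} if an algorithm evaluates it to any requested precision from the transition probabilities. The half-duplex rate $\Ch$ is computable, and by \eqref{eq:trivial} it approximates $\Cs$ within a factor of two. This factor is optimal.

\begin{theorem}
\label{thm:approx}
Let $1\le\alpha<2$.
\begin{enumerate}
\item No computable function $V$ satisfies $V\le\Cs\le\alpha V$ on all discrete memoryless two-way channels.
\item Let $U\ge\Cs$ be the infimum of a uniformly computable sequence of functions. Then $U>\alpha\Cs$ on some channel.
\item If $\alpha>\sqrt2$, no algorithm distinguishes the channels with $\Cs\ge\alpha\Ci>0$ from those with $\Cs\le(2/\alpha)\Ch$.
\end{enumerate}
\end{theorem}

\begin{IEEEproof}
Apply Theorem \ref{thm:main} with $\alpha(1+\eta)<2$. In 1), we would have $V\ge2L/\alpha>(1+\eta)L$ if the machine halts and $V\le(1+\eta)L$ otherwise, which decides the halting problem. In 2), if $U\le\alpha\Cs$ always held, the machine would run forever exactly when some term of the sequence is below $2L$. The non-halting machines would then be recursively enumerable. In 3), halting machines give channels of the first kind and non-halting machines give channels of the second.
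\end{IEEEproof}

\begin{remark}
Part 1) covers every inner bound that can be evaluated by an algorithm, such as a maximum of mutual information expressions over finitely many channel uses with computably bounded auxiliary alphabets. Part 2) covers computable outer bounds and also infinite computable hierarchies of them. In the worst case, none of these improves on the factor in \eqref{eq:trivial}.
\end{remark}

\begin{remark}
The alphabets in Theorem \ref{thm:main} are very large and grow with the machine and with $1/\eta$. The theorem does not limit what can be proved for a fixed channel, or for structured families such as the Gaussian networks of \cite{CD}.
\end{remark}

\section{Conclusion}
\label{sec:conclusion}
The sum capacity of the discrete memoryless two-way channel can be computed within a factor of two and within no smaller factor. No algorithm can tell whether full-duplex interactive coding doubles the half-duplex rate of a given channel or improves it by at most one percent. Computable characterizations of the gain from interaction must therefore use the structure of a particular class of channels. Our construction relies on noise that is private to each node, and it leaves open the best computable factor for deterministic channels and for channels with a common output.

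\end{document}
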